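# Locally indicable Poincaré duality groups of dimension three are 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group is the fundamental group of a closed aspherical 3-manifold if and only if it is a virtually locally indicable $PD_3$ group. We also prove an analogue of Scott's core theorem for $PD_3$ groups that are linear, are virtually residually $p$, or satisfy the weak Atiyah conjecture. Such a group is a 3-manifold group exactly when its virtual first Betti number is positive.

## 1. Introduction

A *$PD_3$ group* is a group $G$ of type FP such that $H^i(G;\mathbb ZG)$ is $\mathbb Z$ for $i=3$ and $0$ otherwise. We do not assume finite presentability. Wall [Wa] asked whether every such group is the fundamental group of a closed aspherical 3-manifold.

A group is *locally indicable* if each nontrivial finitely generated subgroup maps onto $\mathbb Z$. It is *almost coherent* if each finitely generated subgroup is of type $FP_2$. A group $H$ satisfies the *weak Atiyah conjecture* if, for some $m$, the von Neumann rank of every matrix over $\mathbb ZH$ lies in $\frac1m\mathbb Z$.

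### Previous results

Kapovich and Kleiner [KK] developed coarse Alexander duality, later recast by Banerjee and Okun [BO], with a view to building Haken hierarchies for $PD_3$ groups (see also Thomas [Th]). They proved that a one-ended $FP_2$ subgroup of infinite index is the group of a $PD_3$ pair. They conjectured that finite generation suffices. They also identified the construction of splittings along surfaces as the main obstacle to the hierarchy program.

For an almost coherent $PD_3$ group with $b_1>0$, their theorem gives a surface subgroup, but not a splitting over one. See Hillman's survey [Hi].

Positive answers to Wall's question were known in the following cases, among others:

- $G$ has an infinite cyclic normal subgroup (Hillman, Bowditch [Bo]).
- $G$ maps onto $\mathbb Z$ with finitely generated kernel ([HK]; for pairs, [BKK]).
- $G$ is virtually RFRS and $b_1^{(2)}(G)=0$, by Kielak's fibring theorem ([Ki], [FIK]).
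- $G$ is hyperbolic and cubulated (Markovic [Ma], Haïssinsky [Ha]). The general hyperbolic case is Cannon's conjecture, which plays no role here.

Recently Heim and Thomas [HT] obtained a quasi-isometry to a Riemannian $\mathbb R^3$ when $G$ has an unbounded quasimorphism with coarsely connected quasikernel.

### New results

**Theorem A.** *A group is the fundamental group of a closed aspherical 3-manifold if and only if it is a virtually locally indicable $PD_3$ group.*

In particular, bi-orderable $PD_3$ groups and virtually RFRS $PD_3$ groups are 3-manifold groups, with no assumption on $L^2$-Betti numbers.

Call a pair $(H,\{S_i\})$ *geometric* if it is the group pair of a compact aspherical 3-manifold and its $\pi_1$-injective boundary components.

**Theorem B.** *Let $H$ be a finitely generated subgroup of infinite index in an orientable $PD_3$ group. The following are equivalent.*

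1. *$H$ is the fundamental group of a compact 3-manifold.*
2. *$H$ is almost coherent.*
3. *$H$ is locally indicable.*
4. *$H$ satisfies the weak Atiyah conjecture.*
5. *$H$ is virtually residually a finite $p$-group, for some prime $p$.*

*Moreover, an orientable $PD_3$ pair with nonempty boundary is geometric if its group satisfies any of these conditions.*

**Theorem C.** *Let $G$ be a $PD_3$ group that is linear over a field, or is virtually residually $p$, or satisfies the weak Atiyah conjecture, or is almost coherent. Then:*

1. *Every finitely generated subgroup of infinite index is finitely presented.*
2. *$G$ is the fundamental group of a closed aspherical 3-manifold if and only if some finite-index subgroup maps onto $\mathbb Z$ or splits over a closed surface group.*

We do not answer Wall's question in full. By Theorem C, it is equivalent to asking whether every $PD_3$ group is almost coherent and has positive virtual first Betti number.

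The proof has three parts. Section 4 bounds the rank of the relation module of a subgroup. Section 6 turns a homomorphism to $\mathbb Z$ into a splitting along surface groups. Sections 7 and 8 imitate the short hierarchies of Haken manifolds [Ja, Ch. IV].

## 2. Quoted results

A *surface group* is the fundamental group of a closed aspherical surface. Actions on trees have no inversions unless stated otherwise. An action is *minimal* if it has no fixed point and no proper invariant subtree.

A finitely generated group acting on a tree either fixes a point or has a unique minimal subtree. That subtree is cocompact and is the union of the axes. By Grushko and Stallings, a finitely generated torsion-free group is a free product of a free group and finitely many one-ended groups.

**(Q1)** Subgroups of infinite index in a $PD_3$ group have cohomological dimension at most 2 [St]. $PD_2$ groups are surface groups [EM, EL].

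**(Q2)** ([BE, §§4, 6, 8]; [DD, Ch. V].) For $k\ge1$, the pair $(H,\{S_1,\dots,S_k\})$ is an orientable $PD_3$ pair if and only if $H$ is a 2-dimensional duality group with dualizing module $\ker(\bigoplus_i\mathbb Z[H/S_i]\to\mathbb Z)$. In that case:

- the $S_i$ are orientable surface groups;
- Poincaré–Lefschetz duality holds, compatibly with duality on the boundary, so that $\sum\chi(S_i)=2\chi(H)$;
- the double of $H$ along the $S_i$ is an orientable $PD_3$ group.

Conversely, suppose an orientable $PD_3$ group acts minimally on a tree with surface edge groups. Then each vertex group, with its incident edge groups, is an orientable $PD_3$ pair.

**(Q3)** ([MS, III.2.6].) A minimal action of an orientable surface group on a tree with infinite cyclic edge groups is dual to a finite family of disjoint essential simple closed curves. Parallel curves are allowed.

**(Q4)** ([Du]; [DD, Ch. VI].) For each $FP_2$ group $G$ there is a number $\delta$ with the following property. Every $G$-tree receives an equivariant map, taking edges to edges, from a $G$-tree with at most $\delta$ conjugacy classes of edge groups. (The latter tree is dual to tracks in a fixed cocompact 2-complex. Modulo $G$, these fall into boundedly many parallelism classes.)

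**(Q5)** Locally indicable groups satisfy the weak Atiyah conjecture, with $m=1$ [JLo].

**(Q6)** A $PD_3$ group that contains the fundamental group of a closed aspherical 3-manifold is itself such a group. This follows from geometrization and Nielsen realization; see [Hi, §5].

**Lemma 2.1.** *If $(H,\{S_i\})$ is an orientable $PD_3$ pair with nonempty boundary, then some homomorphism $H\to\mathbb Z$ is nonzero on every $S_i$.*

*Proof.* By duality, the image $A$ of $H^1(H;\mathbb Q)$ in $\bigoplus H^1(S_i;\mathbb Q)$ is Lagrangian. If $A$ projected trivially to $H^1(S_i;\mathbb Q)$, then this nonzero summand would lie in $A^\perp=A$, a contradiction. So a generic integral class works. ∎

## 3. Equivariant coarse Alexander duality

In Sections 3–6, $G$ is an orientable $PD_3$ group, normal and of finite index in a group $\Gamma$. Fix a Cayley graph of $\Gamma$ with its left-invariant metric. It is one-ended.

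For $A\subset\Gamma$, let $\mathcal N_R(A)$ be the $R$-neighbourhood and $A^*$ the complement. Let $\partial A$ be the set of endpoints of edges joining $A$ to $A^*$. Following [MSW, BO], we use coarse containment: $A\preceq B$ means $A\subset\mathcal N_R(B)$ for some $R$, and $A\sim B$ means $A\preceq B\preceq A$.

Let $K\le G$ have infinite index, and let $M$ be a left $K$-module. The coinduced module $\mathrm{Co}(M)$ consists of the $K$-equivariant functions $\Gamma\to M$, with $(gf)(x)=f(xg)$. The induced module $\mathrm{In}(M)$ is the submodule of functions with support $\preceq K$. Shapiro's lemma and Poincaré duality give
$$H^1(\Gamma;\mathrm{In}(M))\cong H^1(G;\mathrm{Ind}_K^GM)\cong H_2(K;M).\tag{1}$$
The left side is computed by the $K$-equivariant cochains in Banerjee and Okun's complex for the coarse complement $\Gamma-K$.

Let $\pi_R$ be the set of components of the subgraph spanned by $\Gamma\setminus\mathcal N_R(K)$. The edges leaving $\mathcal N_R(K)$ form finitely many $K$-orbits. Hence $\pi_R$ has finitely many $K$-orbits, and the stabilizer $K_Y$ of each $Y\in\pi_R$ has finitely many orbits on $\partial Y$.

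A function is $\Gamma$-invariant modulo $\mathrm{In}(M)$ exactly when it is locally constant outside some $\mathcal N_R(K)$. So the long exact sequence of $\mathrm{In}(M)\subset \mathrm{Co}(M)$ gives an exact sequence, natural in $M$:
$$0\to M^K\to\varinjlim_R\mathrm{Map}_K(\pi_R,M)\to H_2(K;M)\to H^1(K;M).\tag{2}$$

**Lemma 3.1.** *Suppose that $K\neq1$ and that no nontrivial element of $K$ fixes a nonzero element of $M$. Then $H_2(K;M)\to H^1(K;M)$ is injective.*

*Proof.* Let $f\in\mathrm{Map}_K(\pi_R,M)$ and suppose $f(Y)\ne0$. Then $K_Y=1$, so $\partial Y$ is finite. Since $\Gamma$ is one-ended and $Y$ misses the infinite set $K$, the set $Y$ is finite.

There are finitely many orbits of such components, so they all lie in some $\mathcal N_{R'}(K)$. Thus the direct limit in (2) vanishes. ∎

The next statement is the theorem of Kapovich and Kleiner [KK]. We derive the form we need from (2).

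**Proposition 3.2.** *Let $P\le G$ be one-ended, of type $FP_2$ and of infinite index. There are $R_0$ and a $P$-invariant set $\mathcal E$ of components of $\Gamma\setminus\mathcal N_{R_0}(P)$, none of them $\preceq P$, with the following properties.*

*(a) For each $R\ge R_0$ there is $R'$ such that every point outside $\mathcal N_{R'}(P)$ lies in a member of $\mathcal E$. Two such points in the same member lie in the same component of $\Gamma\setminus\mathcal N_R(P)$.*

*(b) $P$, with the stabilizers of orbit representatives in $\mathcal E$, is an orientable $PD_3$ pair. We have $|\mathcal E|\ge2$, with equality if $P$ is a surface group.*

*Proof.* By (Q1), $P$ is of type FP and has dimension 2. So $\Delta=H^2(P;\mathbb ZP)$ is nonzero and $H_2(P;M)=\mathrm{Hom}_P(\Delta,M)$.

Take $K=P$ and put $A_R=\ker(\mathbb Z\pi_R\to\mathbb Z)$. For injective $M$, sequence (2) gives a natural isomorphism
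$$\varinjlim\mathrm{Hom}_P(A_R,M)\cong\mathrm{Hom}_P(\Delta,M).$$
Both sides are left exact, so this holds for all $M$. By Yoneda's lemma, the inverse system $(A_R)$ is pro-isomorphic to $\Delta$. Thus there are compatible maps $\Delta\to A_R$, injective for $R\geq R_0$, whose image equals the image of $A_{R'}$ for all large $R'$.

The image of $A_{R'}$ in $A_R$ is the augmentation kernel of the set $\mathrm{im}(\pi_{R'}\to\pi_R)$. For $R\ge R_0$ this kernel is nonzero, so it determines the set. These sets therefore stabilize to a set $\mathcal E_R$ with augmentation kernel $\Delta$.

The surjections $\mathcal E_R\to\mathcal E_{R_0}$ induce isomorphisms of augmentation kernels, so they are bijections. This gives (a), with $\mathcal E=\mathcal E_{R_0}$. Part (b) follows from (Q2). ∎

## 4. Finiteness of subgroups

**Theorem 4.1.** *Let $H\le G$ be finitely generated and of infinite index. If $H$ satisfies the weak Atiyah conjecture or is virtually residually $p$, then $H$ is of type $FP_2$.*

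The passage from finite rank to finite generation follows Jaikin-Zapirain and Linton [JLi]. The rank bound comes from Lemma 3.1.

*Proof.* We may pass to a finite-index subgroup, and we may assume $H\ne1$. Choose $n$ generators. There is an exact sequence of right modules
$$0\to J\to\mathbb ZH^n\to\mathbb ZH\to\mathbb Z\to0.$$
By (Q1), $J$ is a direct summand of a free module $F$. We must show that $J$ is finitely generated.

It suffices to find a ring $\Lambda\supset\mathbb ZH$ such that $J\otimes_{\mathbb ZH}\Lambda$ is finitely generated. Indeed, $J$ then involves only finitely many coordinates of $F$, and so is a summand of a free module of finite rank.

*The rank bound.* Let $\mathbb ZH\to\Lambda$ be a homomorphism to a von Neumann regular ring with a Sylvester matrix rank function. Suppose that $h-1$ is invertible in $\Lambda$ for all $h\ne1$.

Finitely generated submodules of projective $\Lambda$-modules are direct summands. The rank function gives them an additive, hence monotone, dimension. We claim that
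$$\dim V\le 2n\quad\text{for every finitely generated submodule }V\subset J\otimes\Lambda.\tag{3}$$

The image of $V$ in $\Lambda^n$ is projective, of dimension at most $n$. So the kernel $V_0$ is finitely generated projective, and it lies in $H_2(H;\Lambda)$. By Lemma 3.1, $V_0$ embeds $\Lambda$-linearly in $H^1(H;\Lambda)$, which is a subquotient of $\Lambda^n$. Being projective, $V_0$ embeds in $\Lambda^n$. This proves (3).

*The Atiyah case.* Let $\Lambda$ be the algebra of operators affiliated with the von Neumann algebra of $H$ [Lü, Ch. 8]. It is regular and its rank function is faithful. Since $H$ is torsion-free, $h-1$ is invertible for $h\neq1$.

A submodule generated by finitely many elements of $J$ has dimension equal to the rank of their coordinate matrix, which lies in $\frac1m\mathbb Z$. By (3), some such submodule has maximal dimension. By faithfulness it is all of $J\otimes\Lambda$.

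*The residually $p$ case.* Choose a descending chain of normal subgroups of $p$-power index with trivial intersection, and let $Q_i$ be the quotients. Let $\Lambda$ be $\prod_i\mathrm{End}_{\mathbb F_p}(\mathbb F_pQ_i)$ modulo the sequences whose normalized rank tends to zero along a nonprincipal ultrafilter. This is a regular ring with a rank function.

For $h\ne1$, the normalized rank of $h-1$ on $\mathbb F_pQ_i$ is $1-1/\mathrm{ord}_{Q_i}(h)$, which tends to 1. So $h-1$ is invertible in $\Lambda$, and (3) applies.

Suppose that $d$ elements of $J$ are linearly independent in $J\otimes_{\mathbb ZH}\mathbb F_p$. Their coordinate matrix has a $d\times d$ submatrix whose augmentation is invertible mod $p$. This submatrix is invertible over each local ring $\mathbb F_pQ_i$, so $d\le2n$ by (3).

Now $\hat\Lambda=\varprojlim(\mathbb Z/p^i)[Q_i]$ is a local ring that contains $\mathbb ZH$ and has residue field $\mathbb F_p$. By Kaplansky's theorem, the projective module $J\otimes\hat\Lambda$ is free. Its rank is $\dim (J\otimes_{\mathbb ZH}\mathbb F_p)\le2n$. ∎

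**Corollary 4.2.** *A subgroup of infinite index in $G$ is locally indicable if and only if it is almost coherent. If $G$ is locally indicable, then $G$ is almost coherent.*

*Proof.* Local indicability gives almost coherence by (Q5) and Theorem 4.1; subgroups of finite index in $G$ are of type FP.

Conversely, a nontrivial finitely generated subgroup has a free factor that is either $\mathbb Z$ or one-ended. A one-ended $FP_2$ subgroup of infinite index maps onto $\mathbb Z$, by Proposition 3.2 and Lemma 2.1. ∎

## 5. Half-spaces

A *half-space* is a set $U\subset\Gamma$, invariant under a surface group $S\le G$, such that $\partial U\preceq S$ and neither $U$ nor $U^*$ is $\preceq S$.

The full stabilizer $S_U$ of $U$ in $G$ acts freely on $\partial U$, on which $S$ has finitely many orbits. So $S_U$ contains $S$ with finite index. It is therefore a surface group, and $\partial U\sim S_U$.

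Complements and $\Gamma$-translates of half-spaces are half-spaces. So are the members $U$ of $\mathcal E$ in Proposition 3.2. We call these the *peripheral half-spaces* of $P$. They satisfy $\partial U\preceq P\subset U^*$.

Consider a family of half-spaces lying in finitely many $\Gamma$-orbits. Cocompactness gives two facts.

- The family is *locally finite*: each point lies in $\partial U$ for only finitely many members $U$.
- There is a constant $c$ such that each $\partial U$ is connected by steps of length at most $c$. So if $d(\partial U,\partial V)>c$, then $\partial U\subset V$ or $\partial U\subset V^*$.

The next lemma is a form of coarse Jordan separation [KK, BO].

**Lemma 5.1.** *Let $V$ be a half-space and $S=S_V$.*

*(a) For all large $R$, there is an $S$-invariant component $Y\subset V$ of $\Gamma\setminus\mathcal N_R(S)$ with $V\setminus Y\preceq S$.*

*(b) Let $C\subset\Gamma$ satisfy $\partial C\preceq V^*$. Then, after possibly exchanging $C$ and $C^*$, we have $V\cap C^*\preceq S$ and $V\preceq C$.*

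*Proof.* By Proposition 3.2, all points far enough from $S$ lie in two components of $\Gamma\setminus\mathcal N_R(S)$. Once $\partial V\subset\mathcal N_R(S)$, one of these lies in $V$ and the other in $V^*$. This gives (a).

In (b) we have $V\cap\partial C\preceq S$. So for large $R$, the connected set $Y$ misses $\partial C$ and lies in $C$ or in $C^*$. Finally $V\preceq Y$, because $S\preceq Y$ by invariance. ∎

Say that a half-space $U$ *crosses* a half-space $V$ if neither $\partial U\preceq V$ nor $\partial U\preceq V^*$.

**Lemma 5.2.** *Let $U,U',V$ be half-spaces.*

*(a) Crossing is symmetric.*

*(b) If $\partial U\preceq V$ and $\partial U'\preceq V^*$, then $U$ and $U'$ do not cross.*

*(c) If $U$ and $V$ cross, then $S_U\cap S_V\neq1$.*

*Proof.* If $\partial U'\preceq V^*$, then Lemma 5.1(b) gives $V\preceq U'$ or $V\preceq U'^*$. The same then holds for any set coarsely contained in $V$, including $\partial V$. This proves (a) and (b).

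For subgroups, $\mathcal N_R(S_U)\cap\mathcal N_R(S_V)\preceq S_U\cap S_V$. If this intersection of subgroups is trivial, then only finitely many edges of a Cayley graph of $S_U$ join $V$ to $V^*$. Since $S_U$ is one-ended, $S_U\preceq V$ or $S_U\preceq V^*$. This proves (c). ∎

### Trees

A *surface tree* is a minimal $\Gamma$-tree in which every $G_e=G\cap\Gamma_e$ is a surface group. Fix a vertex $v_0$. For an oriented edge $e$, put
$$Z_e=\{g\in\Gamma: e\text{ points towards }gv_0\}.$$

For any fixed segment, the elements $g$ that move it over $e$ lie in finitely many cosets $\Gamma_eh$. This gives $\partial Z_e\sim G_e$ and the first statement below. The second holds because the orbit map is Lipschitz.

- If $K\le\Gamma$ preserves a subtree on the side towards which $e$ points, then $K\preceq Z_e$.
- If $e$ lies on the axis of an element of $K$, then neither $K\preceq Z_e$ nor $K\preceq Z_e^*$.

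In particular, $Z_e$ is a half-space, and
$$U\text{ crosses }Z_e\iff e\text{ lies on the axis of an element of }S_U.\tag{4}$$

**Lemma 5.3.** *Let $U_1,\dots,U_k$ be half-spaces such that no two of their translates cross. Then there is a surface tree whose sets $Z_e$ are, up to $\sim$, exactly the translates of the $U_i$ and $U_i^*$.*

*Proof.* We use two theorems of Scott and Swarup on finitely generated groups and finitely generated subgroups [SS, Theorems 2.8 and 2.5].

- A nontrivial $S$-almost invariant set with self-intersection number zero yields a splitting over a subgroup commensurable with $S$.
- Finitely many splittings with pairwise intersection number zero are, up to conjugacy, the edge splittings of a single graph of groups.

A half-space $U$ is a nontrivial $S_U$-almost invariant set. Half-spaces $U,V$ have intersection number zero if, for each $g$, one of the four intersections of $U$ or $U^*$ with $gV$ or $gV^*$ is $\preceq S_U$. For the $U_i$ this holds by Lemma 5.1(b).

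The first theorem therefore gives a splitting whose half-space $Z$ has $\partial Z\sim\partial U_i$. By Lemma 5.1(b), applied to $U_i$ and to $U_i^*$, the set $Z$ agrees with $U_i$ or $U_i^*$ outside a neighbourhood of $\partial U_i$. Discard repetitions and apply the second theorem. ∎

### Clusters

Let $N\le G$. Call a family $\mathcal V$ of half-spaces *$N$-admissible* if it is closed under complements, is a finite union of $N$-orbits, and satisfies $S_U\le N$ for all $U\in\mathcal V$.

A *cluster* is a class of the equivalence relation on $\mathcal V$ generated by crossing and complementation. Clusters are the cross-connected components of [SS2].

**Lemma 5.4.** *Let $I$ be a cluster and $P$ its stabilizer in $N$. Then $P$ is finitely generated and one-ended, and $P\sim\bigcup_{U\in I}\partial U$. If a half-space $V$ crosses no member of $I$, then $P\preceq V$ or $P\preceq V^*$.*

*Proof.* The group $P$ contains $S_U$ for each $U\in I$, and has finitely many orbits on $I$. So it has finitely many orbits on $\bigcup\partial U$. Crossing members have boundaries within distance $c$, so this union is connected by steps of length at most $c$. Hence $P$ is finitely generated.

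Let $P$ act on a tree with trivial edge groups. Each $S_U$ fixes a unique vertex. By Lemma 5.2(c) these vertices all coincide, so $P$ fixes that vertex. Thus $P$ is one-ended.

The last assertion is clear if $I=\{U,U^*\}$. Otherwise every member crosses another. Suppose, say, that $\partial U\preceq V$ for one member. Applying Lemma 5.2(b) along chains of crossings gives $\partial U\preceq V$ and $\partial U\not\preceq V^*$ for every $U\in I$.

It remains to make the constant uniform. If $d(\partial U,\partial V)>c$, then $\partial U\subset V$. By local finiteness, the other members lie in finitely many $S_V$-orbits of half-spaces. The constant in $\partial U\preceq V$ depends only on that orbit. ∎

## 6. Splitting along surfaces

**Theorem 6.1.** *Suppose $G$ is almost coherent. Let $\phi:\Gamma\to\mathbb Z$ be a homomorphism, and let $s_1,\dots,s_k\in\Gamma$, with $k\geq1$, satisfy $\phi(s_i)\ne0$. Then there is a surface tree on which every $s_i$ is hyperbolic.*

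*Proof.* We may assume that $\phi$ is onto and that each $\phi(s_i)>0$. Put $N=G\cap\ker\phi$. A set is $\preceq N$ exactly when $\phi$ is bounded on it.

**Step 1: a separating family.** We construct an $N$-admissible, $\ker\phi$-invariant family $\mathcal W_0$ and a number $L$ such that:

(i) $|\phi|<L$ on $\partial U$ for all $U\in\mathcal W_0$;

(ii) if $\phi(x)\le-L$ and $\phi(y)\ge L$, then some member of $\mathcal W_0$ contains $y$ but not $x$.

By (1), a class in $H_2(K;\mathbb F_2)$ is represented by a $K$-invariant function $z:\Gamma^2\to\mathbb F_2$ that satisfies $z(x,y)+z(y,w)=z(x,w)$ and vanishes on all edges far from $K$. For $K\le K'$, the induced map on $H_2$ corresponds to summing translates over $K'/K$.

Let $u$ be the indicator function of $\{\phi\ge0\}$. Then $u(y)-u(x)$ represents a class in $H_2(N;\mathbb F_2)$. This class comes from a finitely generated subgroup, and hence from the one-ended free factors $P_j$ of that subgroup. So
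$$u(y)-u(x)=\sum_j\sum_{n\in N/P_j}z_j(n^{-1}x,n^{-1}y)+b(y)-b(x),\tag{5}$$
where $z_j$ is a cocycle as above for $P_j$, and $b$ has support $\preceq N$.

Each $P_j$ is of type $FP_2$. Let $\mathcal W_0$ consist of the $\ker\phi$-translates of the peripheral half-spaces of the $P_j$, together with their complements.

Take $L$ large. Then (i) holds, and $b$ vanishes where $|\phi|\ge L$. By Proposition 3.2(a), each point with $|\phi|\geq L$ lies in a peripheral half-space of $P_j$, and $z_j$ vanishes on two such points in the same one. For $x,y$ as in (ii), some term of the double sum in (5) is nonzero. This proves (ii).

**Step 2: tight half-spaces do not cross.** Put $\mathcal W_a=g\mathcal W_0$, where $\phi(g)=a$. Choose $m\ge0$ so large that, for all $a<-m$ and $W\in\mathcal W_a$:

- $\phi\le-L$ on $\partial W$;
- $d(\partial W,\partial U)>c$ for every $U\in\mathcal W_0$.

The family $\mathcal V=\bigcup_{-m\le a\le0}\mathcal W_a$ is $N$-admissible. Call a half-space $V$ *tight* if it satisfies both of the following conditions.

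(T1) $V$ crosses no member of any $\mathcal W_a$ with $a\le0$.

(T2) $\partial V\preceq P$, where $P$ is the stabilizer of some cluster of $\mathcal V$.

Let $V,V'$ be tight and let $\phi(g)\ge0$. By (T1) for $V'$, the half-space $gV'$ crosses no member of $\mathcal V$. By Lemma 5.4 and (T2) for $V$, it does not cross $V$. If $\phi(g)<0$, exchange the roles of $V$ and $V'$. Hence no two translates of tight half-spaces cross.

**Step 3: tight half-spaces exist.** Fix $s=s_i$, and consider a set $C$ with $\partial C\preceq N$. The sequence $s,s^2,\dots$ eventually lies in one of $C,C^*$, and its distance from the other tends to infinity. Write $s^\infty\in C$ if it eventually lies in $C$, and define $s^{-\infty}\in C$ similarly. Among such sets, both conditions pass from $C$ to $C'$ when $C\preceq C'$.

Let $\mathcal S$ be the set of members of $\mathcal W_0$ that contain $s^\infty$ but not $s^{-\infty}$. By (i), there is $n_0$ with $\phi(s^{n_0})\ge L$ such that a member of $\mathcal W_0$ contains $s^{\pm\infty}$ exactly when it contains $s^{\pm n_0}$. So $\mathcal S$ is nonempty by (ii), and finite by local finiteness.

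Choose $U_0\in\mathcal S$ minimal for the preorder $\preceq$. Let $I$ be its cluster in $\mathcal V$, with stabilizer $P$. By Lemma 5.4 and almost coherence, Proposition 3.2 applies to $P$. Let $V$ be the peripheral half-space of $P$ that contains $s^\infty$.

If $U\in I$, then $\partial U\preceq P\subset V^*$. So Lemma 5.1(b) gives
$$V\preceq U\quad\text{whenever } U\in I\text{ and }s^\infty\in U.\tag{6}$$
In particular $V\preceq U_0$, and therefore $s^{-\infty}\notin V$.

We claim that $V$ is tight. Condition (T2) is clear. The members of $I$ do not cross $V$, since their boundaries are $\preceq V^*$. Any other member of $\mathcal V$ has $P$, and hence $\partial V$, coarsely on one side, by Lemma 5.4.

It remains to treat $W\in\mathcal W_a$ with $a<-m$. By (ii), some $U\in\mathcal W_0$ contains $s^\infty$ and misses a point of $\partial W$. By the choice of $m$, we have $\partial W\subset U^*$. By Lemma 5.2(b), it suffices to show that $\partial V\preceq U$.

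This follows from (6) if $U\in I$, and it is clear if $P\preceq U$. By Lemma 5.4, the only remaining case is $P\preceq U^*$. Then $\partial U_0\preceq U^*$. Since $U$ and $U_0$ both contain $s^\infty$, Lemma 5.1(b) gives $U\preceq U_0$. Hence $U\in\mathcal S$, and minimality gives $U_0\preceq U$. Thus
$$\partial V\preceq V\preceq U_0\preceq U,$$
which proves the claim.

We now have, for each $i$, a tight half-space that contains $s_i^\infty$ but not $s_i^{-\infty}$. By Step 2, Lemma 5.3 applies to these half-spaces. In the resulting tree, $\langle s_i\rangle$ is coarsely contained in neither side of some edge. So $s_i$ is hyperbolic. ∎

## 7. Small pairs are geometric

Call an orientable $PD_3$ pair $(H,\{S_1,\dots,S_k\})$, with $k\ge1$, *small* if the following holds. Whenever $H$ splits nontrivially over a surface group $C$ with every $S_i$ elliptic, $C$ is commensurable with a conjugate of some $S_i$.

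**Theorem 7.1.** *A small pair whose group $H$ is locally indicable is geometric.*

*Proof.* **Step 1: reflect.** Form $\Gamma$ by amalgamating $H$ with $S_i\times\langle r_i\rangle$ along $S_i$ for each $i$, where $r_i$ has order 2. Generate $\Gamma$ by the $r_i$ and a finite generating set of $H$. Let $G$ be the kernel of the map $\Gamma\to\mathbb Z/2$ that kills $H$ and none of the $r_i$. Then $G$ is the double of $H$, an orientable $PD_3$ group.

In the Bass–Serre tree, regard the vertices of type $S_i\times\langle r_i\rangle$ as midpoints of edges. This gives a tree $D$ with vertex set $\Gamma/H$ and base vertex $o$. Its subdivision is a surface tree.

Each edge $\epsilon$ of $D$ has setwise stabilizer $G_\epsilon\times\langle r_\epsilon\rangle$. Here $G_\epsilon$ is conjugate to some $S_i$, and $r_\epsilon$ inverts $\epsilon$. Every involution of $\Gamma$ fixes exactly one point of $D$. Let $\Omega\cong\bigsqcup H/S_i$ be the set of edges at $o$.

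Let $\rho:\Gamma\to H$ be the retraction that kills the $r_i$. The group $G\cap\ker\rho$ acts freely on $D$, so it is free. Hence $G$ is locally indicable, and it is almost coherent by Corollary 4.2.

Compose $\rho$ with the homomorphism of Lemma 2.1, and apply Theorem 6.1. We obtain a surface tree $T$ in which no $G_\epsilon$ is elliptic.

**Step 2: construct surfaces with boundary.** Let $T_\epsilon\subset T$ be the minimal subtree of $G_\epsilon$. For an edge $e$ of $T$, let $D_e\subset D$ be the union of the axes of $G_e$, which may be empty. By (4) and the symmetry of crossing,
$$e\subset T_\epsilon\iff\epsilon\subset D_e.\tag{7}$$

Suppose these conditions hold. We claim that $G_e\cap G_\epsilon\cong\mathbb Z$. It is nontrivial because $G_\epsilon$ is one-ended.

The involution $r_\epsilon$ commutes with $G_\epsilon$, so it fixes every axis of $G_\epsilon$ pointwise. In particular it fixes $e$. The group $G_e\rtimes\langle r_\epsilon\rangle$ has no central involution, because $G_e$ is not elliptic in $D$. By Nielsen realization, this group is a discrete cocompact group of isometries of the Euclidean or hyperbolic plane. The subgroup $G_e\cap G_\epsilon$ acts freely and discretely on the fixed set of $r_\epsilon$, which is a point or a line. This proves the claim.

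By (Q3), $T_\epsilon$ is dual to an invariant system of lines in a plane $\Pi_\epsilon$, on which $G_\epsilon$ acts freely and cocompactly. Likewise, each nonempty $D_e$ is dual to a system of lines in a $G_e$-plane.

Let $\bar T$ be the $H$-tree obtained from $T$ by collapsing every edge outside $\bigcup_{\epsilon\in\Omega}T_\epsilon$. It is minimal and cocompact. No finite-index subgroup of any $G_\epsilon$, for $\epsilon\in\Omega$, is elliptic in it.

For an edge $e$ of $\bar T$, we have $o\in D_e$ by (7). Let $\tilde F_e$ be the closed region of the $G_e$-plane that corresponds to $o$. It is a contractible surface with nonempty boundary, on which $H_e=G_e\cap H$ acts freely and cocompactly. Its boundary lines are indexed by those $\epsilon\in\Omega$ with $e\subset T_\epsilon$. The edge groups $H_e$ are finitely generated, so the vertex groups $H_v$ of $\bar T$ are too.

Glue the boundary line of $\tilde F_e$ labelled $\epsilon$ to the line of $\Pi_\epsilon$ labelled $e$. Both lines have stabilizer $G_e\cap G_\epsilon$, so this can be done $H$-equivariantly. The result is a 2-complex
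$$\tilde X=\bigcup_{\epsilon\in\Omega}\Pi_\epsilon\ \cup\bigcup_{e\subset\bar T}\tilde F_e$$
with a free cocompact $H$-action.

For a vertex $v$ of $\bar T$, let $\tilde B_v\subset\tilde X$ be the union of the $\tilde F_e$ with $e$ incident to $v$, together with the closed regions of the planes $\Pi_\epsilon$ that correspond to $v$. This is a surface without boundary. So $B_v=\tilde B_v/H_v$ is a closed surface, not yet known to be connected.

**Step 3: each $H_v$ is free.** Suppose instead that $H_v$ has a one-ended free factor $P$. Let $U$ be a peripheral half-space of $P$, with stabilizer $S$ in $P$. Since $S$ is elliptic in $\bar T$,
$$S\text{ is not commensurable with any }G_\epsilon,\ \epsilon\in\Omega.\tag{8}$$

No translate $gU$ crosses $U$. There are four cases.

- If $g\notin H$, an edge of $D$ separates $o$ from $go$. These vertices are fixed by $S$ and $gSg^{-1}$ respectively, so Lemma 5.2(b) applies.
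- If $g\in H\setminus H_v$, an edge of $T$ separates the subtrees that collapse to $v$ and $gv$. These are preserved by $S$ and $gSg^{-1}$ respectively, so Lemma 5.2(b) applies again.
- If $g\in H_v\setminus P$, then $P\cap gPg^{-1}=1$, so Lemma 5.2(c) applies.
- If $g\in P$, then $\partial(gU)\preceq P\subset U^*$.

Lemma 5.3 gives a surface tree $T'$ with an edge $e'$ such that $Z_{e'}\sim U$. Every conjugate of $S$ is elliptic in $D$, so no translate of $U$ crosses any $Z_\epsilon$. By (4), every $S_i$ is elliptic in $T'$.

If $e'$ lay on an axis of $H$, then $H$ would split nontrivially, relative to the $S_i$, over $H\cap G_{e'}$. This group is commensurable with $S$, so smallness would contradict (8).

Hence $H\preceq V^*$, where $V$ is $U$ or $U^*$. By Lemma 5.1(a), $V$ contains a nonempty connected $S$-invariant set $Y$ that is disjoint from $H$. By our choice of generators, $Yo$ lies in a single component of $D\setminus\{o\}$. So $S$ fixes some $\epsilon\in\Omega$. A surface subgroup of $G_\epsilon$ has finite index, which contradicts (8).

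**Step 4: each $\tilde B_v$ is connected.** Let $\tilde X'$ be a component of $\tilde X$, with stabilizer $H'$. The quotient $X'=\tilde X'/H'$ is a component of $\tilde X/H$. It contains at least one of the closed surfaces $\Sigma_1,\dots,\Sigma_k$ covered by the planes $\Pi_\epsilon$.

Modulo 2, the cycle $\sum_{\Sigma_i\subset X'}[\Sigma_i]$ is the sum of those components of the surfaces $B_v$ that map to $X'$, where $v$ runs over orbit representatives. This holds because each $F_e=\tilde F_e/H_e$ occurs twice. By Step 3, the fundamental group of each such component has free image in $H'$. So the cycle vanishes in
$$H_2(H';\mathbb F_2)=H_2(H;M),\qquad M=\mathbb F_2[H/H'].$$

This cycle is the image of an element of $\bigoplus_iH_2(S_i;M)=\bigoplus_iM^{S_i}$. The $i$th coordinate of that element is a single coset if $\Sigma_i\subset X'$, and is zero otherwise. By exactness, the element comes from $H_3(H,\{S_i\};M)=M^H$, which maps diagonally. So all its coordinates equal a single $H$-fixed coset. Thus $H'=H$, and $X'$ contains every $\Sigma_i$. It follows that $\tilde X$ is connected.

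The sets $\tilde B_v$ are arranged along the tree $\bar T$. A path that leaves $\tilde B_v$ through $\tilde F_e$ must return through the same connected set $\tilde F_e$. Hence $\tilde B_v$ is connected. Equivalently, $B_v$ is connected and $\pi_1B_v\to H_v$ is onto.

**Step 5: fill in handlebodies.** We use a classical argument. Realize $\pi_1B_v\to H_v$ by a map to a rose, transverse to the midpoints of its edges. The preimage of the midpoints is a family of disjoint two-sided circles. Let $\Theta_v$ be its dual graph.

The epimorphism factors through $\pi_1\Theta_v$, so $\chi(\Theta_v)\le\chi(H_v)$. Surgery on the circles gives one closed surface, of Euler characteristic at most 2, for each vertex of $\Theta_v$. Therefore
$$\chi(B_v)\le2\chi(\Theta_v)\le2\chi(H_v).\tag{9}$$

On the other hand, summing over orbits and using (Q2),
$$\sum_v\chi(B_v)=\sum_i\chi(\Sigma_i)+2\sum_e\chi(F_e)=2\chi(H)+2\sum_e\chi(H_e)=2\sum_v\chi(H_v).$$

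So equality holds throughout (9). The surgered surfaces are then spheres, and $\pi_1\Theta_v\to H_v$ is an isomorphism because free groups of finite rank are Hopfian. Attach 2-handles to $B_v\times[0,1]$ along the circles, and cap off the spheres with balls. This gives a handlebody with boundary $B_v$ and fundamental group $H_v$. Its universal cover has boundary $\tilde B_v$.

Glue these universal covers equivariantly along the $\tilde F_e$, following $\bar T$. The result is a contractible 3-manifold with a free cocompact $H$-action and with boundary $\bigsqcup_{\epsilon\in\Omega}\Pi_\epsilon$. Its quotient realizes the pair. ∎

## 8. Proofs of the main theorems

In this section $\Gamma=G$.

**Proposition 8.1.** *Let $G$ be an orientable $PD_3$ group with a surface tree $T$ whose vertex groups are locally indicable. Then every vertex pair of $T$ is geometric, and $G$ is the fundamental group of a closed aspherical 3-manifold.*

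*Proof.* For a surface tree $T_1$, let $n(T_1)$ be the number of its edge groups up to conjugacy and commensurability. We first show that $n(T_1)\le\delta$, with $\delta$ as in (Q4).

Take $T'\to T_1$ as in (Q4), and pass to the minimal subtree of $T'$. This subtree maps onto $T_1$. None of its edge groups is free: a nontrivial splitting over a free group would give $\operatorname{cd}G\le2$, by (Q1) and Mayer–Vietoris. Subgroups of infinite index in surface groups are free. So each edge group of $T_1$ contains an edge group of $T'$ with finite index, which proves the bound.

Among the surface trees that collapse onto $T$, choose $T_1$ with $n(T_1)$ maximal. We claim that its vertex pairs are small.

Suppose $G_v$ splits nontrivially over a surface group $C$, with the incident edge groups elliptic. Refining $T_1$ by this splitting gives another surface tree. By maximality, $C$ is commensurable with $G_e$ for some edge $e$ of $T_1$. The surface group $C\cap G_e$ fixes both $v$ and $e$, so it fixes an edge incident to $v$. It has finite index in the stabilizer of that edge, which proves the claim.

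By Theorem 7.1, the vertex pairs of $T_1$ are geometric. Isomorphisms of surface groups are induced by homeomorphisms, so the resulting manifolds can be glued according to the graph of groups. Gluing aspherical manifolds along $\pi_1$-injective aspherical boundary components preserves asphericity. Gluing along the collapsed edges realizes the vertex pairs of $T$, and gluing along all edges realizes $G$. ∎

**Proof of Theorem B.** First, an orientable $PD_3$ pair with nonempty boundary and locally indicable group is geometric. This is Proposition 8.1 applied to its double.

The implication (1)⇒(5) is [AF], and (3)⇒(4) is (Q5). Conditions (4) and (5) pass to subgroups, so each implies (2) by Theorem 4.1. Conditions (2) and (3) are equivalent by Corollary 4.2.

Now assume (2) and (3). By Proposition 3.2, each one-ended free factor of $H$ is the group of a $PD_3$ pair, and this pair is geometric. Taking a boundary connected sum of these manifolds and a handlebody gives (1).

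The final assertion follows because the group of a pair has infinite index in its double. ∎

**Proof of Theorem C.** Finitely generated linear groups are virtually residually $p$ for some $p$, by Platonov's theorem. Applying Theorem B inside the orientation subgroup gives part 1, and shows that $G$ is almost coherent.

Suppose that a finite-index subgroup $G_0$ maps onto $\mathbb Z$ or splits over a surface group. We may take $G_0$ orientable. In either case $G_0$ has a surface tree, by Theorem 6.1 in the first case. The vertex groups have infinite index, so they are locally indicable by Corollary 4.2. Now apply Proposition 8.1 and (Q6).

Conversely, every closed aspherical 3-manifold has a finite cover with $b_1>0$ ([Ag]; see [AFW]). ∎

**Proof of Theorem A.** A virtually locally indicable $PD_3$ group has an orientable, locally indicable subgroup of finite index. This subgroup maps onto $\mathbb Z$, and it is almost coherent by Corollary 4.2. Apply Theorem C and (Q6).

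Conversely, a closed aspherical 3-manifold has an orientable irreducible finite cover with $b_1>0$. The fundamental group of that cover is locally indicable [Ho]. ∎
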